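\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Periodic mean convex domains]{Periodic mean convex domains and the strong half-space theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study mean convex domains in $\R^n$ which have disconnected boundary and are invariant under a discrete group $\Z^{n-3}$. Gromov conjectured that they are slabs. We prove this in every dimension, with one necessary exception: the boundary may be an infinite periodic stack of hypersurfaces, each lying between two parallel hyperplanes. We also prove that two disjoint connected properly embedded minimal hypersurfaces of $\R^n$ are separated by a hyperplane, unless their distance in the ball of radius $R$ is $O(1/R)$. No bound on area or curvature is assumed.
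\end{abstract}
\maketitle

\section{Introduction}
A complete manifold with nonnegative Ricci curvature and mean convex boundary is a product $\Sigma\times[0,\ell]$ as soon as its boundary is disconnected and has a compact component. This is Kasue's version \cite{Kas1983} of the Cheeger--Gromoll theorem. Without compactness, the question is already delicate for domains in Euclidean space. By a \emph{mean convex domain} we mean a closed connected domain $X\subset\R^n$, $n\ge3$, whose boundary is $C^2$ and has nonnegative mean curvature. We say that a hyperplane \emph{separates} two components of $\partial X$ if the two components of $\R^n\setminus X$ which they bound lie on opposite sides of it.

For $n=3$, the strong half-space theorem of Hoffman and Meeks \cite{HM1990} forces such a domain to be a slab if its boundary is disconnected. For $n\ge4$ this fails, as two disjoint parallel catenoids show. Gromov \cite{Gro2019} proposed two statements which should survive in all dimensions. The first says that the mean curvature has infimum zero on each boundary component. It was recently proved by Ge \cite{Ge2026} and by Xue \cite{Xue2026}. The second asks for full rigidity when only three directions are not periodic:
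\begin{conjecture}[Section 3, Conjecture 4 in \cite{Gro2019}]\label{conj}
The only $\Z^{n-3}$-invariant mean convex domains in $\R^n$ with disconnected boundaries are slabs between parallel hyperplanes.
\end{conjecture}

If the group may permute infinitely many boundary components, an exception has to be made. Stack disjoint catenoids periodically along their axis in $\R^4$, as in the example recalled in \cite{Ge2026}, and multiply the domain they bound by $\R^{n-4}$. Our main theorem shows that stacking is the only way in which the conjecture can fail.

\begin{theorem}\label{thm:Main}
Let $X\subset\R^n$ be a mean convex domain with disconnected boundary, invariant under a discrete group of isometries $\Gamma\cong\Z^{n-3}$. Then any two components of $\partial X$ are separated by a hyperplane contained in $X$, and one of the following holds.
\begin{enumerate}
\item $X$ is a slab between two parallel hyperplanes.
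\item There are a hyperplane $P\subset X$ and $\gamma\in\Gamma$ such that the hyperplanes $\gamma^kP$, $k\in\Z$, are parallel and distinct. Every component of $\partial X$ lies between two consecutive ones and has an infinite orbit.
\end{enumerate}
In particular, Conjecture \ref{conj} is true if $\Gamma$ preserves a component of $\partial X$, or if $\partial X$ has finitely many components.
\end{theorem}

The group may contain screw motions. Its rank cannot be lowered: the product of $\R^{n-4}$ with the domain between two catenoids in $\R^4$ satisfies neither alternative. Our second theorem needs no symmetry.

\begin{theorem}\label{thm:Gap}
Let $X\subset\R^n$ be a mean convex domain with disconnected boundary, let $\Sigma$ be a component of $\partial X$, and set
\[
\ell(R)=\inf\{d(x,\partial X\setminus\Sigma):\ x\in\Sigma,\ |x|\le R\}.
\]
If $\limsup_{R\to\infty}R\,\ell(R)=\infty$, then $\Sigma$ is separated from every other component of $\partial X$ by a hyperplane contained in $X$.
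\end{theorem}

This gives a Euclidean substitute for Kasue's theorem, in which the distance need not be attained.

\begin{corollary}\label{cor:Slab}
If the boundary of a mean convex domain $X\subset\R^n$ consists of two components at distance $\ell>0$, then $X$ contains a slab of width $\ell$ which separates them. This applies in particular to the domain between two connected properly embedded minimal hypersurfaces at positive distance.
\end{corollary}

The power of $R$ in Theorem \ref{thm:Gap} is the best one valid in all dimensions. For even $n\ge8$, the domain between two smooth area minimizing hypersurfaces on opposite sides of the Simons cone \cite{BDG1969,HS1985} contains no hyperplane, and $\ell(R)$ is comparable to $R^{-\alpha_n}$, where
\[
\alpha_n=\frac{n-3}{2}-\sqrt{\frac{(n-3)^2}{4}-(n-2)}\longrightarrow1\qquad(n\to\infty).
\]
We determine neither the best power in a fixed dimension, nor the smallest rank for which the separation statement of Theorem \ref{thm:Main} holds.

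The classical approach is to find a stable minimal hypersurface in $X$ and to show that it is flat. It yields a separating hyperplane whenever the stable Bernstein theorem is available, for instance for $n\le6$ \cite{CL2024,CLMS2024,Maz2024}. That theorem is false for $n\ge8$. Moreover, the hypersurface minimizes area only inside $X$, so that comparison with spheres gives no area bound. Hence parabolicity and the estimates of \cite{SSY1975} are not available, even in the periodic case. Neither is the Bernstein theorem of Colding and Minicozzi for hypersurfaces of sublinear height, see \cite{CM2026b}. The distance between minimal hypersurfaces is studied in \cite{CM2026a}, and embedded tubes around stable hypersurfaces of low dimension in \cite{NS2007}. The closest relative of Theorem \ref{thm:Gap} is the theorem of Ecker and Huisken \cite{EH1990} that an entire minimal graph with $|Du|=o(|x|+|u|)$ is flat. We borrow their idea of dividing the curvature by a positive Jacobi field.

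Here is an outline of the proof. In place of a stable hypersurface we use a smooth, almost minimal graph over $X$, of height $-R$ on one part of the boundary and $R$ on the rest. Its area, weighted by the vertical component of the normal, is the volume of $X$. If no separating hyperplane exists, the norm $|A|$ of the second fundamental form can be modified to a strict subsolution of the Jacobi equation. The maximum principle then gives Theorem \ref{thm:Gap}. For Theorem \ref{thm:Main} we integrate, and cubic volume growth turns out to be exactly critical. We find that $|A|$ is of order $1/r$ on a definite part of the volume at each distance $r$, and that $A$ is asymptotically parallel. Averaging over all scales produces an invariant measure of a hypoelliptic operator. Its density has to be positive, while the volume bound forces it to vanish somewhere.

\section{Proof of Theorem \ref{thm:Main}}
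Each component $\Sigma$ of $\partial X$ divides $\R^n$ into two sides, and we denote by $U_\Sigma$ the side which misses $X$. These open sets are the components of $\R^n\setminus X$. Their closures are disjoint and form a locally finite family. Let $Z$ be the closure of a union of some of them. If $f$ is $C^2$ and $f|_Z$ has a local maximum at a point $y$ with $Df(y)\ne0$, then
\begin{equation}\label{eq:MP}
\tr_{Df(y)^\perp}D^2f(y)\le0 .
\end{equation}
Indeed, $y\in\partial X$, the mean curvature vector at $y$ is a nonnegative multiple of $Df(y)$, and $\Delta_{\partial X}f(y)\le0$.

The main step is the separation statement. Suppose that two components $\Sigma_-\ne\Sigma_+$ are not separated by any hyperplane contained in $X$. Choose $p_\pm\in U_{\Sigma_\pm}$ and let $I$ be the segment joining them. No hyperplane contained in $X$ meets $I$. Since $X$ is closed, $I$ has a compact neighborhood $K$ such that
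\begin{equation}\label{eq:NoPlane}
\text{no hyperplane contained in $X$ meets $K$.}
\end{equation}

The quotient of $\Gamma$ by the stabilizer of $\Sigma_-$ is residually finite. Passing to a subgroup of finite index, we may therefore assume that $\Sigma_+$ is not in the orbit of $\Sigma_-$. Let $Z_-$ be the closure of $\Gamma U_{\Sigma_-}$ and $Z_+$ the closure of the union of the remaining $U_\Sigma$. These sets are disjoint and invariant. We write $d_\pm=d(\cdot,Z_\pm)$.

The group $\Gamma$ acts freely, and it preserves an affine subspace $E$ of dimension $n-3$ on which it acts as a lattice of translations \cite[Theorem II.7.1]{BH1999}. Place the origin in $E$, and let $\pi$ be the orthogonal projection onto $E^\perp=\R^3$. The function $r=|\pi(x)|$ is invariant, and $\{r\le\rho\}/\Gamma$ is compact, with volume a constant multiple of $\rho^3$.

Fix smooth invariant functions $\chi:\R^n\to[0,1]$ and $\psi:\R^n\to[-1,1]$, such that $\chi=1$ near $I$, $\chi$ is supported in $\Gamma K$, and $\psi=\pm1$ near $Z_\pm$. For $R\ge1$ and $0\le\delta\le1$ consider the equation
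\begin{equation}\label{eq:PDE}
\cM u:=\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=h(x,u),\qquad
h(x,t)=\delta\chi(x)^2\Big(\frac tR-\psi(x)\Big).
\end{equation}
The right-hand side prevents $u/R$ from developing a jump near $I$, as the fidelity term does in total variation denoising \cite{CCN2007}. Positive constants $c,C$ never depend on $R$, and they do not depend on $\delta$ until it is fixed.

We use Perron's method, with continuous sub- and supersolutions in the viscosity sense. Since $h_t\ge0$, these can be compared with $C^2$ super- and subsolutions on bounded domains, the Dirichlet problem is solvable on small balls, and bounded solutions satisfy interior estimates; see \cite[Chapters 10, 14--16]{GT2001} and \cite{Kor1986}. Thus the infimum of a bounded nonempty family of supersolutions is a smooth solution in an open set, provided that the family is closed under minima and under replacement by solutions on small balls in that set.

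\begin{lemma}\label{lem:Existence}
There is a continuous invariant function $u:\R^n\to[-R,R]$ which equals $\pm R$ on $Z_\pm$ and is a smooth solution of \eqref{eq:PDE} in the interior of $X$.
\end{lemma}
\begin{proof}
The constant $R$ is a supersolution and $-R$ is a subsolution. Let $u$ be the infimum of all continuous $v:X\to[-R,R]$ which are supersolutions in the interior and equal $R$ on $\partial Z_+$. It is an invariant smooth solution. It remains to construct barriers.

Let $y\in\partial Z_-$. Choose a ball $B_s(y)$ on which $\psi=-1$, so small that $d_-$ is $C^2$ on $X\cap \overline{B_s(y)}$. There $\Delta d_-\le0$ by mean convexity. Set
\[
v=-R+2Rs^{-2}|x-y|^2+g(d_-),\qquad g(d)=k_1^{-1}\log(1+k_2d).
\]
Since $D^2d_-(Dd_-,\cdot)=0$ and $g''=-k_1g'^2$, on $X\cap B_s(y)$ we have
\[
(1+|Dv|^2)^{3/2}\cM v\le -k_1g'^2+k_0(1+g'^2),
\]
with $k_0$ independent of $k_1,k_2$. Take $k_1=2k_0$ and $k_2=k_1e^{2k_1R}$. Where $v<R$ we have $g'\ge1$, so $\cM v\le0\le h(x,v)$. Hence $u\le\min\{R,v\}$, and $u\to-R$ at $y$. The symmetric construction at a point of $\partial Z_+$ gives a subsolution, which lies below every competitor by comparison. So $u\to R$ there, and we extend $u$ by $\pm R$.
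\end{proof}

Let $G\subset\R^n\times\R$ be the graph of $u$ over the interior of $X$. We denote its points by $(x,t)$ and set
\[
W=\sqrt{1+|Du|^2},\quad \nu=\frac{(-Du,1)}{W},\quad A=-d\nu,\quad H=\tr A=h|_G .
\]
From now on $\nabla$ and $\Delta$ refer to $G$, and $L=\Delta+|A|^2$. We have the standard formula for the Gauss map and Simons' identity \cite{Sim1968}:
\begin{equation}\label{eq:Simons}
\Delta\nu=-\nabla H-|A|^2\nu,\qquad \Delta A=\nabla^2H+HA^2-|A|^2A .
\end{equation}
The vertical component of the first one reads
\begin{equation}\label{eq:Jacobi}
W\,L(1/W)=\partial_\nu h-h_tW .
\end{equation}
By the definition of $h$, on $G$ we also have
\begin{equation}\label{eq:Source}
|H|+|Dh|\le C\delta\chi,\qquad |\nabla^2H|\le C\delta(1+|A|)\one_{\Gamma K}.
\end{equation}
Fix $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. We also write $\eta$ for the function $\eta(t/R)$ on $G$.

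\begin{lemma}\label{lem:Ball}
If $\delta>0$, the set $K\cap\{|u|<R/2\}$ contains a ball of radius $c\delta$.
\end{lemma}
\begin{proof}
Let $\phi=\chi_0(x)\eta$, where the cutoff $\chi_0$ equals $1$ near $I$ and is supported in $K\cap\{\chi=1\}$. Then $\phi$ has compact support in $G$. On this support, \eqref{eq:Jacobi} gives
\[
\Delta\log W=|A|^2+|\nabla\log W|^2+h_tW-\partial_\nu h\ge\frac{\delta}{R}W-C .
\]
At a maximum of $\phi^2W$ we have $\Delta\log W\le-2\Delta\log\phi\le C\phi^{-2}$. Hence $\phi^2W\le CR/\delta$ everywhere, and $|Du|\le CR/\delta$ where $\chi_0=1$ and $|u|\le R/2$. Center the ball at a zero of $u$ on $I$.
\end{proof}

We now construct the subsolution. The assumption \eqref{eq:NoPlane} enters only through the next lemma.

\begin{lemma}\label{lem:Psi}
There are $r_1\ge1$, independent of $R$ and $\delta$, and invariant $C^2$ functions $\Psi,\omega$ on $G$, such that $\Gamma K\subset\{r<r_1\}$ and
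\begin{gather*}
\one_{\Gamma K}\le\Psi\le C\omega,\qquad \one_{\Gamma K}\le\omega\le C\one_{\{r<r_1\}},\\
\Delta\Psi\ge\omega(1-C|A|^2),\qquad |\nabla\Psi|^2\le C\Psi\omega(1+|A|^2).
\end{gather*}
\end{lemma}
\begin{proof}
Write $\nu'$ for the component of $\nu\in S^n$ in $\R^n$. Given $(x_0,\nu_0)\in K\times S^n$, by \eqref{eq:NoPlane} there is $p\in\R^n\setminus X$ with $\langle x_0-p,\nu_0'\rangle=0$. Set $s=d(p,X)>0$, $b=|x_0-p|^2+2$ and
\[
\zeta(x,\nu)=b-|x-p|^2-16bs^{-2}\langle x-p,\nu'\rangle^2 .
\]
Then $\zeta>1$ near $(x_0,\nu_0)$.

At a point of $G$ where $\zeta>0$ we have $|x-p|\ge s$ and $|\langle x-p,\nu'\rangle|\le s/4$. Let $v=D_x\zeta\in\R^n$. Since $\langle v,x-p\rangle\le-2|x-p|^2$, we have $|v|\ge2s$. The part of $v$ tangent to $G$ satisfies
\[
|v^T|^2=|v|^2-\langle v,\nu'\rangle^2\ge3s^2 .
\]
This is clear if $|\nu'|\le1/2$. Otherwise, the component of $v$ orthogonal to $\nu'$ already has squared length $4(|x-p|^2-\langle x-p,\nu'\rangle^2/|\nu'|^2)\ge3s^2$. Using \eqref{eq:Simons} and \eqref{eq:Source}, we get on $\{\zeta>0\}$
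\[
|\nabla\zeta|^2\ge s^2-C|A|^2,\qquad |\nabla\zeta|^2+|\Delta\zeta|\le C(1+|A|^2).
\]
So for every sufficiently large $m$,
\[
\Delta\zeta_+^m=m\zeta_+^{m-2}\big((m-1)|\nabla\zeta|^2+\zeta\Delta\zeta\big)\ge\zeta_+^{m-2}(1-C_m|A|^2).
\]
Cover $K\times S^n$ by finitely many sets $\{\zeta>1\}$ and fix a common $m\ge5$. Let $\Psi=\sum\zeta_+^m$ and $\omega=\sum\zeta_+^{m-2}$, the sums being taken over these functions and their $\Gamma$-translates. The number of nonzero terms at any point is bounded. The estimate of $\nabla\Psi$ is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:F}
For all sufficiently small $\delta\ge0$ and all $R\ge1$, there is a positive invariant function $F\in C^2(G)$ such that
\begin{gather}
c\one_{\Gamma K}\le F\le C\big(|A|+R^{-1}+\one_{\{r<r_1\}}\big),\label{eq:F1}\\
\frac{|\nabla A|^2+|\nabla F|^2}{F}+(1+|A|^2)\one_{\Gamma K}\le C\,LF,\label{eq:F2}\\
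F^2\le C\,(R\,LF+R^{-2}).\label{eq:F3}
\end{gather}
\end{lemma}
\begin{proof}
We need a refined Kato inequality, as in \cite{SSY1975}. The tensor $T=\nabla A$ is totally symmetric. In an orthonormal frame put $Q=|\nabla A|^2-|\nabla_1A|^2=\sum_{i\ge2,j,k}T_{ijk}^2$. Then $\sum_{(j,k)\ne(1,1)}T_{1jk}^2\le2Q$ and $T_{111}=\nabla_1H-\sum_{i\ge2}T_{ii1}$. It follows that
\begin{equation}\label{eq:Kato}
Q\ge c_0|\nabla A|^2-|\nabla H|^2,\qquad c_0=\frac1{2n+1}.
\end{equation}

Set $\theta=R^{-1}+\delta\chi^2$ and $a=(|A|^2+\theta^2)^{1/2}$. By \eqref{eq:Source},
\begin{equation}\label{eq:Theta}
|\nabla H|^2+|\nabla\theta|^2+\theta|\Delta\theta|\le C\delta a\one_{\Gamma K}.
\end{equation}
If the first vector of the frame is parallel to $\nabla a$, then $|\nabla a|^2\le|\nabla_1A|^2+|\nabla\theta|^2$, so that $a\Delta a\ge\langle A,\Delta A\rangle+\theta\Delta\theta+Q$. With \eqref{eq:Simons}, \eqref{eq:Source}, \eqref{eq:Kato} and \eqref{eq:Theta}, this gives
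\[
La\ge c_0\frac{|\nabla A|^2}{a}-C\delta(1+|A|^2)\one_{\Gamma K}.
\]

For $\lambda\ge1$, the function $g_\lambda(a)=a/(1+\lambda a)$ has $0<g_\lambda'\le1$ and $g_\lambda''\ge-2/a$, and $g_\lambda-ag_\lambda'=\lambda a^2/(1+\lambda a)^2$ is increasing in $a$. Let
\[
f=a+\varepsilon\big(g_1(a)+g_R(a)\big),\qquad \varepsilon=c_0/8 .
\]
Then $a\le f\le3a$. From $Lf=f'La+f''|\nabla a|^2+|A|^2(f-af')$ we obtain
\begin{equation}\label{eq:Lf}
\begin{aligned}
Lf\ge{}&\frac{c_0}2\frac{|\nabla A|^2}{a}+\frac{\varepsilon|A|^4}{(1+|A|)^2}+\frac{\varepsilon R|A|^4}{(1+R|A|)^2}\\
&-C\delta(1+|A|^2)\one_{\Gamma K}.
\end{aligned}
\end{equation}

Now put $F=f+\varepsilon_1\Psi$. By Lemma \ref{lem:Psi}, $L\Psi\ge\omega(1-C_1|A|^2)$. Where $C_1|A|^2\le1/2$, this is at least $c\omega(1+|A|^2)$. Elsewhere the second term on the right of \eqref{eq:Lf} is at least $c(1+|A|^2)$, and it absorbs $\varepsilon_1C_1\omega|A|^2$ if $\varepsilon_1$ is small. Fix such an $\varepsilon_1$. For small $\delta$ the last term of \eqref{eq:Lf} is absorbed too, and
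\[
C\,LF\ge\frac{|\nabla A|^2}{a}+\omega(1+|A|^2)+\frac{R|A|^4}{(1+R|A|)^2}.
\]
This implies \eqref{eq:F2}, because $|\nabla F|^2/F\le|\nabla f|^2/f+\varepsilon_1|\nabla\Psi|^2/\Psi$, the last term being omitted where $\Psi=0$. Finally $\varepsilon_1\Psi\le F\le C(|A|+R^{-1}+\omega)$, which gives \eqref{eq:F1}. It also gives \eqref{eq:F3}, since $R|A|^4/(1+R|A|)^2\ge|A|^2/(4R)$ where $R|A|\ge1$.
\end{proof}

We integrate over $G/\Gamma$ with respect to $dx$, which is $1/W$ times the area element. By Green's formula and \eqref{eq:Jacobi}, every $f\in C^2_c(G/\Gamma)$ satisfies
\begin{equation}\label{eq:Green}
\int Lf\,dx=\int f\,(\partial_\nu h-h_tW)\,dx .
\end{equation}
We now fix $\delta>0$ so small that Lemma \ref{lem:F} holds and $F|\partial_\nu h|\le\frac14LF$. This is possible by \eqref{eq:Source}, \eqref{eq:F1} and \eqref{eq:F2}. Let $\beta_\rho=\beta(r/\rho)$, where the cutoff $\beta$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Let $D_\rho\subset G/\Gamma$ be the compact set on which $r\le\rho$ and $t/R\in\operatorname{supp}\eta$.

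\begin{lemma}\label{lem:Integrals}
For all large $R$ we have
\begin{align}
&\int_{D_\rho}|A|^2\,dx\le C\rho,\qquad \int_{D_\rho}|A|\,dx\le C\rho^2 &&(r_1\le\rho\le2R),\label{eq:E1}\\
&\int_{D_R}\frac{|\nabla A|^2}{F}\,dx\le C,\label{eq:E2}\\
&\int_{\{\rho\le r\le2\rho\}}\eta^2|A|\,dx\ge c\rho^2 &&(r_1\le\rho\le R^{1/2}).\label{eq:E3}
\end{align}
\end{lemma}
\begin{proof}
Let $\tilde\eta$ be a cutoff of the same kind as $\eta$ which equals $1$ on $\operatorname{supp}\eta$. For $f=\tilde\eta\beta_\rho$ we have $|\Delta f|\le C\rho^{-2}\one_{\{r\le2\rho\}}+CR^{-1}\one_{\Gamma K}$. Since $h_t\ge0$, \eqref{eq:Green} gives $\int f|A|^2dx\le C\rho$. Together with the Cauchy--Schwarz inequality this proves \eqref{eq:E1}, for every choice of $\eta$. In particular $\int_{D_\rho}F\,dx\le C\rho^2$.

Next let $r_1\le\rho\le R$ and $\phi=\eta\beta_\rho$, and apply \eqref{eq:Green} to $f=\phi^2F$. By \eqref{eq:F2},
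\[
4\phi|\nabla\phi||\nabla F|\le\tfrac14\phi^2LF+CF|\nabla\phi|^2 .
\]
By the choice of $\delta$ we conclude that $\int\phi^2LF\,dx\le C\int F(|\nabla\phi|^2+|\Delta\phi^2|)\,dx$. Here
\[
|\nabla\phi|^2+|\Delta\phi^2|\le\frac{C\eta^2}{\rho^2}\one_{\{\rho\le r\le2\rho\}}+\frac{C}{\rho R}\one_{D_{2\rho}}+\frac CR\one_{D_{r_1}} .
\]
Using \eqref{eq:F1}, we get
\begin{equation}\label{eq:Key}
\int\phi^2LF\,dx\le\frac{C}{\rho^2}\int_{\{\rho\le r\le2\rho\}}\eta^2|A|\,dx+\frac{C\rho}{R}.
\end{equation}
The right-hand side is bounded by \eqref{eq:E1}. With $\rho=R$ and $\tilde\eta$ in place of $\eta$, this gives \eqref{eq:E2}. On the other hand, by \eqref{eq:F2} and Lemma \ref{lem:Ball}, the left-hand side of \eqref{eq:Key} is bounded below by a positive constant. This gives \eqref{eq:E3}.
\end{proof}

The estimates \eqref{eq:E1} and \eqref{eq:E3} have the same order, so there is no contradiction yet. To find one we pass to scale invariant variables. Regard $A$ as a symmetric endomorphism of $\R^{n+1}$ with $A\nu=0$, and $\pi$ as the orthogonal projection $\R^{n+1}\to\R^3$. Let $\cP$ be the manifold of triples $(y,\nu,S)$, where $y\in\R^3$, $\nu\in S^n$, and $S$ is a symmetric endomorphism of $\R^{n+1}$ with
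\[
S\nu=0,\qquad \tr S=0,\qquad |S|=1 .
\]
Where $r\ge r_1$ and $A\ne0$, the graph $G$ is minimal and we have the map
\[
J=\big(|A|\,\pi(x),\ \nu,\ A/|A|\big)\in\cP .
\]
For $e\in\R^{n+1}$ put $\xi=e-\langle e,\nu\rangle\nu$, and define a vector field on $\cP$ by
\[
V_e=\big(\pi(\xi),\ -S\xi,\ S^2\xi\otimes\nu+\nu\otimes S^2\xi\big).
\]
Here $(v\otimes w)z=\langle w,z\rangle v$. On $(\nu,S)$, the field $V_e$ acts as the infinitesimal rotation $\nu\otimes S\xi-S\xi\otimes\nu$. Summing over an orthonormal basis of $\R^{n+1}$, we set
\[
\cL=\sum_eV_e^2-y\cdot\partial_y .
\]

\begin{lemma}\label{lem:Chain}
Let $\varphi\in C_c^\infty(\cP)$ and $\Phi=|A|\,\varphi\circ J$. With $C$ depending on $\varphi$,
\begin{gather*}
|\nabla\Phi|\le C(|A|^2+|\nabla A|),\\
\big|L\Phi-|A|^3(\cL\varphi)\circ J\big|\le C\Big(|A||\nabla A|+\frac{|\nabla A|^2}{|A|}\Big).
\end{gather*}
\end{lemma}
\begin{proof}
Write $\varphi^{(k)}=|A|^k\varphi\circ J$. This is a function of $(x,\nu,A)$. Let $\partial_A\varphi^{(k)}$ be its gradient among the trace-free symmetric tensors on $\nu^\perp$, with $x$ and $\nu$ fixed. Its Euclidean components have the form $\tilde\varphi^{(k-1)}$ with $\tilde\varphi\in C_c^\infty(\cP)$, and
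\[
\langle\partial_A\varphi^{(1)},A\rangle=(\varphi+y\cdot\partial_y\varphi)^{(1)}.
\]
The Euclidean derivatives along the tangent field $\xi=e^T$ are $D_\xi\nu=-A\xi$ and $D_\xi A=\nabla_\xi A+A^2\xi\otimes\nu+\nu\otimes A^2\xi$. Therefore
\begin{equation}\label{eq:Chain}
\xi(\varphi^{(k)})=(V_e\varphi)^{(k+1)}+\langle\partial_A\varphi^{(k)},\nabla_\xi A\rangle .
\end{equation}
This proves the first estimate. It also shows that $|\nabla(\partial_A\varphi^{(1)})|\le C(|A|+|\nabla A|/|A|)$. Since $\sum_e\nabla_{e^T}e^T=0$, we have $\Delta=\sum_e\nabla_{e^T}\nabla_{e^T}$. Applying \eqref{eq:Chain} twice, we find
\[
\Delta\Phi=\sum_e(V_e^2\varphi)^{(3)}+\langle\partial_A\varphi^{(1)},\Delta A\rangle+O\Big(|A||\nabla A|+\frac{|\nabla A|^2}{|A|}\Big).
\]
As $\Delta A=-|A|^2A$, the middle term is $-(\varphi+y\cdot\partial_y\varphi)^{(3)}$. Adding $|A|^2\Phi=\varphi^{(3)}$ completes the proof.
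\end{proof}

\begin{lemma}\label{lem:Measure}
There is a nonzero Radon measure $\sigma\ge0$ on $\cP$ such that
\begin{equation}\label{eq:Invariant}
\int|y|^{-3}d\sigma<\infty,\qquad \int\cL\varphi\,d\sigma=0\quad\text{for all }\varphi\in C_c^\infty(\cP).
\end{equation}
\end{lemma}
\begin{proof}
The compact group $O(E)\times O(E^\perp)$ contains the linear parts of $\Gamma$. It acts on $\cP$ and commutes with $\cL$. Let $\bar\varphi$ denote the average of $\varphi$ over this group, so that $\bar\varphi\circ J$ is $\Gamma$-invariant. Choose $\vartheta\in C_c^\infty(-\frac34,0)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-\frac23,-\frac14]$. Put
\[
\tau=\tau_1\tau_2,\qquad \tau_1=\eta^2(1-\beta_{r_1}),\qquad \tau_2=\vartheta\Big(\frac{\log|A|}{\log R}\Big),
\]
with $\tau_2=0$ where $A=0$, and define $\sigma_R$ by
\[
\int\varphi\,d\sigma_R=\frac1{\log R}\int_{D_R}\tau|A|^3\,\bar\varphi\circ J\,dx .
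\]
Since $|y|\circ J=r|A|$, cubic volume growth gives
\[
\int|y|^{-3}d\sigma_R\le\frac1{\log R}\int_{\{r_1\le r\le R\}}r^{-3}dx\le C .
\]
Hence $\sigma_R$ converges vaguely, along a sequence $R\to\infty$, to a measure $\sigma$ with $\int|y|^{-3}d\sigma\le C$.

We show that $\sigma\ne0$. By the volume bound and \eqref{eq:E1}, the sets $\{r|A|<1/b\}$ and $\{r|A|>b\}$ contribute at most $C\rho^2/b$ to the integral in \eqref{eq:E3}. For a large fixed $b$, the integral of $\eta^2|A|^3$ over
\[
\{\rho\le r\le2\rho,\ \ 1/b\le r|A|\le b\}
\]
is therefore at least $c$. If $R^{1/3}\le\rho\le R^{1/2}$ and $R$ is large, then $\tau=\eta^2$ on this set. Summing over dyadic $\rho$, we see that the compact set $\{1/b\le|y|\le b\}$ has $\sigma_R$-measure at least $c$. The same holds for $\sigma$.

It remains to prove the second condition in \eqref{eq:Invariant}. We may assume $\varphi=\bar\varphi$, and we let the constants depend on $\varphi$. On the support $T$ of $\tau\Phi$ we have $r\ge r_1$, $R^{-3/4}\le|A|\le1$ and $r|A|\le C$. So for large $R$ the set $T$ is contained in $D_R$, and $F\le C|A|$ on it. By the volume bound and \eqref{eq:E2},
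\begin{equation}\label{eq:OnT}
\int_T|A|^3dx\le C\log R,\qquad \int_T\frac{|\nabla A|^2}{|A|}\,dx\le C .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{eq:E1}, for $r_1\le\rho\le R$,
\begin{equation}\label{eq:OnT2}
\int_T|A||\nabla A|\,dx\le C\sqrt{\log R},\qquad \int_{T\cap D_\rho}|\nabla A|\,dx\le C\rho .
\end{equation}
On $T$ the cutoffs satisfy
\begin{gather*}
|\nabla\tau_1|\le CR^{-1}+C\one_{\{r\le2r_1\}},\qquad |\Delta\tau_1|\le CR^{-2}+C\one_{\{r\le2r_1\}},\\
|\nabla\tau_2|\le\frac{C}{\log R}\frac{|\nabla A|}{|A|},\qquad
|\Delta\tau_2|\le\frac{C}{\log R}\Big(|A|^2+\frac{|\nabla A|^2}{|A|^2}\Big),
\end{gather*}
where the last estimate uses Simons' identity. Combining them with $|\Phi|\le C|A|$, Lemma \ref{lem:Chain}, \eqref{eq:E1}, \eqref{eq:OnT} and \eqref{eq:OnT2}, we get
\[
\int\big(|\nabla\tau||\nabla\Phi|+|\Phi\Delta\tau|\big)dx\le C .
\]
Since $h$ vanishes near $T$, \eqref{eq:Green} gives $\int L(\tau\Phi)\,dx=0$. Thus $|\int\tau L\Phi\,dx|\le C$, and Lemma \ref{lem:Chain} yields
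\[
\Big|\int\cL\varphi\,d\sigma_R\Big|\le\frac{C}{\sqrt{\log R}}\longrightarrow0 .\qedhere
\]
\end{proof}

We will contradict this by the theorems of H\"ormander \cite{Hor1967} and Bony \cite{Bon1969}, in the following form. Consider an operator $\sum_{j\ge1}Y_j^2+Y_0+q$ on a connected manifold, where the $Y_j$ are smooth vector fields and $q$ is a smooth function. Suppose that the $Y_j$ with $j\ge1$ and their iterated brackets span every tangent space. Then every distribution in its kernel is smooth, and a nonnegative function in its kernel which vanishes at one point vanishes identically.

\begin{lemma}\label{lem:NoMeasure}
A Radon measure $\sigma\ge0$ on $\cP$ which satisfies \eqref{eq:Invariant} is zero.
\end{lemma}
\begin{proof}
Suppose $\sigma\ne0$. The operator $\cL$ commutes with multiplication by smooth functions of $(\tr S^3,\dots,\tr S^n)$. Disintegrate the finite measure $|y|^{-3}\sigma$ with respect to this map, and multiply the conditional measures by $|y|^3$. Testing with a countable dense family of functions $\varphi$, we see that almost all the resulting measures satisfy \eqref{eq:Invariant}. So we may assume that $\sigma$ is carried by the closed submanifold on which $S$ has given eigenvalues. On it, $N=\ker S\cap\nu^\perp$ is a smooth map to a Grassmannian, which is constant along the fields $V_e$ and $y\cdot\partial_y$. After a second disintegration, $N$ is fixed as well. Then $\sigma$ is carried by $\R^3\times\mathcal O$, where $\mathcal O$ is the orbit of one pair $(e_0,S_0)$ under $O(N^\perp)$. The stabilizer contains a reflection, so $\mathcal O$ is an orbit of $SO(N^\perp)$ and is connected.

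We check that the $V_e$ satisfy the bracket condition on $\R^3\times\mathcal O$. Let $e_1,\dots,e_n$ be an orthonormal basis of $e_0^\perp$ with $S_0e_i=\kappa_ie_i$. Consider the surjective submersion
\[
\R^{n+1}\rtimes SO(N^\perp)\to\R^3\times\mathcal O,\qquad (z,O)\mapsto(\pi(z),\,Oe_0,\,OS_0O^{-1}),
\]
and the left invariant vector fields
\[
Y_i=(e_i,\kappa_i\Omega_i),\qquad \Omega_i=e_0\otimes e_i-e_i\otimes e_0,\qquad 1\le i\le n .
\]
The fields $\sum_i\langle e,Oe_i\rangle Y_i$ project to the $V_e$, and they generate the same module over the smooth functions as the $Y_i$. It is therefore enough to show that the $Y_i$ generate the Lie algebra of this group.

If $\kappa_j=0$, then $Y_j=(e_j,0)$. If $\kappa_j\ne0$, there is an $i$ with $\kappa_i\kappa_j<0$, because $S_0$ is trace-free. We compute
\[
[Y_i,Y_j]=\kappa_i\kappa_j\,(0,[\Omega_i,\Omega_j]),\qquad
[[Y_i,Y_j],Y_i]=\kappa_i\kappa_j\,(e_j,\kappa_i\Omega_j).
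\]
Comparing with $Y_j$, we obtain $(e_j,0)$ and $(0,\Omega_j)$, and their bracket gives $(e_0,0)$. The $\Omega_j$ with $\kappa_j\ne0$ generate $\mathfrak{so}(N^\perp)$. This proves the bracket condition.

The adjoint of $\cL$ on $\R^3\times\mathcal O$ differs from $\sum_eV_e^2$ by terms of lower order. By H\"ormander's theorem, $\sigma$ has a smooth density. Since $|y|^{-3}$ is not integrable near $0\in\R^3$, this density vanishes on $\{0\}\times\mathcal O$. By Bony's theorem it vanishes identically, a contradiction.
\end{proof}

Lemmas \ref{lem:Measure} and \ref{lem:NoMeasure} are incompatible. Hence any two components of $\partial X$ are separated by a hyperplane contained in $X$. The alternative in Theorem \ref{thm:Main} now follows from two barrier arguments, which are variants of those in \cite{HM1990}. The first one holds for every mean convex domain.

\begin{lemma}\label{lem:Wedge}
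Any two hyperplanes disjoint from the same set $U_\Sigma$ are parallel.
\end{lemma}
\begin{proof}
Otherwise, in suitable Euclidean coordinates, $Z=\overline{U_\Sigma}$ lies in a wedge $\{|x_2|\le kx_1\}$. Fix $q\in Z$ and set $b=q_1+1$. Using the penalty of \cite{Ge2026}, put
\[
f=x_1^2+x_2^2-mx_1-\tfrac1n\sqrt{1+|x|^2}.
\]
It attains a maximum on $Z\cap\{x_1\le b\}$. For large $m$ we have $\partial_1f<0$ on this set, and $f<f(q)$ on $Z\cap\{x_1=b\}$. The trace of $D^2f$ on any hyperplane is at least $1$, which contradicts \eqref{eq:MP}.
\end{proof}

Let $P\subset X$ be a hyperplane separating two boundary components, let $e$ be its unit normal, and set $z=\langle x,e\rangle$. By Lemma \ref{lem:Wedge}, all the hyperplanes $\gamma P$ are parallel. After passing to a subgroup of index at most two, we have $z\circ\gamma=z+c_\gamma$ with constants $c_\gamma$. If some $c_\gamma\ne0$, we are in the second case of the theorem.

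Assume that all $c_\gamma$ vanish. Then $e\in E^\perp$, and the length $\varrho$ of the projection of $x$ to the $2$-plane $E^\perp\cap e^\perp$ is invariant. Let $Z$ be the closure of the union of the $U_\Sigma$ lying above $P$. It is nonempty and invariant. We claim that $z_+=\inf_Zz$ is attained. If not, by compactness modulo $\Gamma$ there is $b>0$ such that $z\ge z_++2b$ on $Z\cap\{\varrho\le1\}$. Put
\[
f=g(\varrho)-(z-z_+),\qquad g(\varrho)=b-\varepsilon\Big(\log\varrho-\frac1\varrho\Big).
\]
For small $\varepsilon>0$, the function $f$ is negative on $Z\cap\{\varrho=1\}$ and positive somewhere on $Z\cap\{\varrho>1\}$. On the latter set it tends to $-\infty$ as $r\to\infty$, so it attains a maximum there. But for $\varrho\ge1$,
\[
(1+g'^2)\tr_{Df^\perp}D^2f=g''+\frac{g'+g'^3}{\varrho}\ge\frac{\varepsilon(1-8\varepsilon^2)}{\varrho^3}>0,
\]
contrary to \eqref{eq:MP}. This proves the claim.

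By the strong maximum principle, the component of $\partial Z$ on which $z_+$ is attained is the hyperplane $\{z=z_+\}$. Thus $Z=\{z\ge z_+\}$. The same argument applies below $P$, so $X$ is a slab. Theorem \ref{thm:Main} is proved. \qed

\section{Proof of Theorem \ref{thm:Gap}}
Suppose that $\Sigma$ and some other component of $\partial X$ are not separated by a hyperplane contained in $X$. We will show that $\ell(R)\le C/R$ for all large $R$. Let $Z_-=\overline{U_\Sigma}$, let $Z_+$ be the closure of the rest of $\R^n\setminus X$, and choose $I$ and $K$ as before. Lemmas \ref{lem:Psi} and \ref{lem:F} were proved by pointwise calculations from \eqref{eq:NoPlane}. With $\Gamma$ trivial, $r=|x|$ and $\delta=0$, they hold for every minimal graph over an open subset of $X$.

Take $R$ so large that $I\subset B_{R/8}$ and $\ell(2R)\le R$, and set $\Lambda=2R/\ell(2R)$.

\begin{lemma}\label{lem:Lipschitz}
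There is a $\Lambda$-Lipschitz function $u:\R^n\to[-R,R]$ which equals $\pm R$ on $Z_\pm\cap B_R$ and is a smooth solution of $\cM u=0$ in the interior of $X\cap B_R$.
\end{lemma}
\begin{proof}
Let a $C^2$ function $\varphi$ touch $d_-$ from below at $x\notin Z_-$, and let $y\in Z_-$ be a nearest point to $x$. Since $\varphi\le|\cdot-y|$ near $x$, we have $D\varphi(x)=(x-y)/|x-y|=:e$ and $D^2\varphi(e,e)\le0$ at $x$. The function $\varphi(\cdot+x-y)$ has a local maximum on $Z_-$ at $y$, so $\tr_{e^\perp}D^2\varphi(x)\le0$ by \eqref{eq:MP}. Consequently
\[
\overline u=\min\{R,-R+\Lambda d_-\}
\]
is a supersolution off $Z_-$. In the same way, $\underline u=\max\{-R,R-\Lambda d_+\}$ is a subsolution off $Z_+$.

A path from $Z_-$ to $Z_+$ meets both $\Sigma$ and $\partial X\setminus\Sigma$. If it passes through $B_R$, its length is therefore at least $\ell(2R)$. Hence $d_-+d_+\ge\ell(2R)$ and $\underline u\le\overline u$ on $B_R$.

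Let $\mathcal S$ be the family of continuous functions $v$ on $\R^n$ which are supersolutions off $Z_-$ and satisfy $\min\{\underline u,\overline u\}\le v\le\overline u$. Let $u=\inf\mathcal S$. In the interior of $X\cap B_R$ the lower bound is the subsolution $\underline u$, so $u$ is a smooth solution there by Perron's method. It has the required values on $Z_\pm\cap B_R$.

For $v\in\mathcal S$ and $z\in\R^n$, the function $v_z=\min\{\overline u,v(\cdot+z)+\Lambda|z|\}$ also belongs to $\mathcal S$. Indeed, the lower bound is $\Lambda$-Lipschitz, and $v_z(x)<\overline u(x)$ implies $|z|<d_-(x)$, so that $v$ is a supersolution near $x+z$. It follows that $u\le u(\cdot+z)+\Lambda|z|$.
\end{proof}

Let $G$ be the graph of $u$ over the interior of $X\cap B_R$, and let $F$ be given by Lemma \ref{lem:F}. The function
\[
\phi=\Big(1-\frac{4(|x|^2+t^2)}{R^2}\Big)_+
\]
has compact support in $G$. Along $I$, the function $u$ passes from $-R/8$ to $R/8$. So there is a point of $I$ where $|u|\le R/8$ and $|Du|\ge cR$. By \eqref{eq:F1},
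\begin{equation}\label{eq:Lower}
\max_G\phi^2FW\ge cR .
\end{equation}
At the maximum point we have $\nabla\log W=-\nabla\log F-2\nabla\log\phi$. Since $\Delta\log W=|A|^2+|\nabla\log W|^2$, we get there
\begin{align*}
0&\ge\frac{LF}{F}-|\nabla\log F|^2+|\nabla\log W|^2+2\Delta\log\phi\\
&\ge\frac{LF}{F}-\frac{C}{R\phi}|\nabla\log F|-\frac{C}{R^2\phi^2}.
\end{align*}
By \eqref{eq:F2} we have $|\nabla\log F|^2\le C\,LF/F$, and hence $LF\le CF/(R\phi)^2$. Inserting this in \eqref{eq:F3} gives $\phi^2F\le C/R$ at the maximum point. As $W\le1+\Lambda$, \eqref{eq:Lower} becomes
\[
cR\le\frac CR\Big(1+\frac{2R}{\ell(2R)}\Big).
\]
Thus $\ell(2R)\le C/R$ for all large $R$, and Theorem \ref{thm:Gap} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:Slab}]
Let $U_\pm$ be the two components of $\R^n\setminus X$. By Theorem \ref{thm:Gap}, there is a unit vector $e$ such that $z=\langle x,e\rangle$ satisfies $\sup_{U_-}z\le\inf_{U_+}z$. For $0\le s<\ell$, the sets $U_-$ and $U_+-se$ are at positive distance, and the complement of their union is again a mean convex domain. So they are separated by a hyperplane, which is orthogonal to $e$ by Lemma \ref{lem:Wedge}. The open intervals $z(U_-)$ and $z(U_+)-s$ are therefore disjoint for all $s\in[0,\ell)$. This means that $\inf_{U_+}z-\sup_{U_-}z\ge\ell$.
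\end{proof}

\begin{thebibliography}{CLMS24}

\bibitem[BDG69]{BDG1969} E.~Bombieri, E.~De Giorgi and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem[Bon69]{Bon1969} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[BH99]{BH1999} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CCN07]{CCN2007} V.~Caselles, A.~Chambolle and M.~Novaga, \emph{The discontinuity set of solutions of the TV denoising problem and some extensions}, Multiscale Model. Simul. \textbf{6} (2007), 879--894.

\bibitem[CL24]{CL2024} O.~Chodosh and C.~Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

\bibitem[CLMS24]{CLMS2024} O.~Chodosh, C.~Li, P.~Minter and D.~Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

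\bibitem[CM26a]{CM2026a} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Distance between minimal surfaces and flows}, arXiv:2605.10589.

\bibitem[CM26b]{CM2026b} T.~H.~Colding and W.~P.~Minicozzi II, \emph{A dichotomy for minimal submanifolds}, arXiv:2607.29502.

\bibitem[EH90]{EH1990} K.~Ecker and G.~Huisken, \emph{A Bernstein result for minimal graphs of controlled growth}, J. Differential Geom. \textbf{31} (1990), 397--400.

\bibitem[Ge26]{Ge2026} J.~Ge, \emph{Unbounded mean convex domains in Euclidean space}, arXiv:2605.16802.

\bibitem[GT01]{GT2001} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gro19]{Gro2019} M.~Gromov, \emph{Mean curvature in the light of scalar curvature}, Ann. Inst. Fourier \textbf{69} (2019), 3169--3194; numbering as in arXiv:1812.09731.

\bibitem[HS85]{HS1985} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

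\bibitem[HM90]{HM1990} D.~Hoffman and W.~H.~Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. \textbf{101} (1990), 373--377.

\bibitem[H\"or67]{Hor1967} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem[Kas83]{Kas1983} A.~Kasue, \emph{Ricci curvature, geodesics and some geometric properties of Riemannian manifolds with boundary}, J. Math. Soc. Japan \textbf{35} (1983), 117--131.

\bibitem[Kor86]{Kor1986} N.~Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. \textbf{45}, Part 2 (1986), 81--89.

\bibitem[Maz24]{Maz2024} L.~Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem[NS07]{NS2007} B.~Nelli and M.~Soret, \emph{Stably embedded minimal hypersurfaces}, Math. Z. \textbf{255} (2007), 493--514.

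\bibitem[SSY75]{SSY1975} R.~Schoen, L.~Simon and S.-T.~Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\bibitem[Sim68]{Sim1968} J.~Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem[Xue26]{Xue2026} H.~Xue, \emph{A Frankel type theorem in Euclidean and hyperbolic spaces}, arXiv:2605.19679.

\end{thebibliography}

\end{document}
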